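# Euclidean Preferences Stay Hard When Extra Dimensions Are Allowed

Claude

*Autonomous unpublished manuscript*

**Abstract.** A preference profile is $d$-Euclidean if voters and alternatives can be placed in $\mathbb R^d$ so that every voter ranks the alternatives by distance. For each $d\ge2$, recognising such profiles is $\exists\mathbb R$-complete, and their embeddings can require exponentially many bits. Both facts concern a prescribed dimension, so one might hope to escape them by allowing a larger one. We show that this fails. There is an $\varepsilon>0$ such that it is NP-hard to distinguish 2-Euclidean profiles from profiles that are not even $N^\varepsilon$-Euclidean, where $N$ is the number of voters and alternatives. The number 2 is optimal unless P = NP. The reduction is deterministic, produces complete strict rankings, and does not use the PCP theorem. We also prove unconditionally that, for every fixed $d$, some 2-Euclidean profiles need $2^{N^{\Omega(1/d)}}$ bits in every rational $d$-dimensional embedding. The hardness result extends to many other spatial models.

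## 1. Introduction

Spatial models explain preferences by proximity. They are used to locate parties in a political space, to scale stimuli in psychology, and to represent users and items in recommender systems. In each case one observes rankings and looks for a low-dimensional picture that accounts for them. This task is known as multidimensional unfolding [Bennett and Hays 1960].

In one dimension, the task takes polynomial time [Doignon and Falmagne 1994]. Peters [2016] proved that in every fixed dimension $d\ge2$ it is complete for the existential theory of the reals, and that the coordinates may need exponentially many bits. He left open how these difficulties might be mitigated.

The most natural mitigation is to allow more dimensions. Someone who wants a compact model of planar data would usually accept an embedding in $\mathbb R^{10}$, or even in $\mathbb R^{\log N}$. The existing proofs do not rule this out. They rest on the rigidity of hyperplane arrangements, and give no information once there is a spare dimension. As far as we know, they left open that every 2-Euclidean profile could be embedded in $\mathbb R^3$ in polynomial time.

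We show that both obstacles survive. Unless P = NP, no polynomial-time algorithm embeds every 2-Euclidean profile in dimension $N^\varepsilon$ (Theorem 4.1 and Corollary 4.2). This holds even for single-crossing profiles. To exclude a fixed dimension $d$, it suffices to use $O(d^3)$ voters. Moreover, some 2-Euclidean profiles have no rational embedding of polynomial size in any dimension up to order $\log N/\log\log N$ (Corollary 5.2).

The proofs use only that a $d$-Euclidean profile has a utility matrix of rank at most $d+1$. As a result, enriching the model does not help either. We obtain NP-hardness for candidate valences, voter-specific metrics, $\ell_p$-metrics with even $p$, and spherical and hyperbolic spaces (Section 6).

## 2. Related Work

Elkind, Lackner and Peters [2022] survey structured preferences. Bogomolnaia and Laslier [2007] show that dimension $\min\{|V|,|A|-1\}$ always suffices for voters $V$ and alternatives $A$. Bulteau and Chen [2022] study small planar profiles, and Dvořák et al. [2025] give practical tests for the plane. The least rank of a utility matrix is also called the *monotone rank*, and Lienkaemper [2024] proved that recognising monotone rank two is $\exists\mathbb R$-complete. We know of no earlier hardness of approximation for either parameter beyond what exact recognition implies.

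Several neighbouring problems have been studied. For sign rank, see Bhangale and Kopparty [2015] and Alon, Moran and Yehudayoff [2016]. Hardt et al. [2014] and Chawin and Haviv [2025] prove rank gaps for matrix completion. Guruswami, Ren and Tang [2026] use moment matrices to prove rank gaps for matrix spaces over finite fields. In the last two settings the input prescribes numerical entries or linear equations, whereas we must extract all arithmetic from rankings. Arvanitakis, Chatziafratis and Luo [2026] and Dorfer et al. [2026] study a different relaxation, in which some ordinal or geometric constraints may be violated.

Exponential lower bounds on precision in a prescribed dimension go back to Goodman, Pollack and Sturmfels [1989]. Peters derived his from the work of Kang and Müller [2012] and McDiarmid and Müller [2013].

We borrow several ideas.

- Our linear program is in the style of Sherali and Adams [1990], and hashing modulo primes is as in Fredman, Komlós and Szemerédi [1984].
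- Lemma 4.3 uses the leverage-score reweighting of Cohen et al. [2015], and resembles the rank extractors of Gabizon and Raz [2008].
- Lemma 4.6 is a discrete form of the classical fact that linearly dependent ridge functions are polynomials [Kagan, Linnik and Rao 1973].
- Fixing an order by separating scales is familiar from universality proofs [Shor 1991].

## 3. Preliminaries

### 3.1 Euclidean preferences

A *profile* $V$ is a finite family of strict linear orders $\succ_v$ on a finite set $A$. We put $N=|V|+|A|$ and $[k]=\{1,\dots,k\}$. The profile is *$d$-Euclidean* if there is a map $x:V\cup A\to\mathbb R^d$ such that $a\succ_v b$ implies $\|x(v)-x(a)\|<\|x(v)-x(b)\|$. The least such $d$ is its *Euclidean dimension*. The profile is *single-crossing* if the voters can be ordered so that the preference between any two alternatives changes at most once.

### 3.2 Utility matrices

A *utility matrix* for $V$ is a real matrix $U=(U_v(a))$ such that $a\succ_vb$ implies $U_v(a)>U_v(b)$. We call $V$ *planar linear* if it has a utility matrix of the form $U_v(a)=\alpha_a+q_v\beta_a$. We call $q_v$ the *slope* of $v$.

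**Proposition 3.1.** *Every planar linear profile is 2-Euclidean and single-crossing. Every $d$-Euclidean profile has a utility matrix of rank at most $d+1$.*

*Proof.* Place $a$ at $(\alpha_a,\beta_a)$ and $v$ at $R(1,q_v)$. Up to a term depending only on $v$, their squared distance is $-2RU_v(a)+\alpha_a^2+\beta_a^2$. This gives the correct rankings for large $R$. Ordering the voters by slope shows that the profile is single-crossing. For the second claim, take $U_v(a)=2\langle x(v),x(a)\rangle-\|x(a)\|^2$. ∎

We use two elementary facts. First, a strictly diagonally dominant matrix is nonsingular. Second, consider a homogeneous linear system with coefficients in $\{0,1\}$, and with at most $r$ equations and $r$ unknowns. A vector that violates each equation by at most $\eta$ is within $r!\,\eta$ of an exact solution in every coordinate. To see this, choose a maximal nonsingular submatrix and correct the corresponding coordinates by Cramer's rule.

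## 4. The Gap Problem for Euclidean Preferences

We study the following promise problem.

| $(2,d)$-GAP-EUCLIDEAN | |
|---|---|
| *Instance:* | a profile $V$ that is either 2-Euclidean or not $d$-Euclidean |
| *Question:* | is $V$ 2-Euclidean? |

**Theorem 4.1.** *Given a 3-CNF formula $\psi$ and an integer $d\ge2$, one can construct in time polynomial in $|\psi|$ and $d$ a profile $V$ with $O(d^3)$ voters such that:*

1. *if $\psi$ is satisfiable, then $V$ is planar linear;*
2. *if $\psi$ is unsatisfiable, then $V$ has no utility matrix of rank at most $d$.*

**Corollary 4.2.** *For some $\varepsilon>0$, the problem $(2,N^\varepsilon)$-GAP-EUCLIDEAN is NP-hard. For each fixed $d\ge2$, the problem $(2,d)$-GAP-EUCLIDEAN is NP-hard with $O(d^3)$ voters. In both cases, the yes-instances can be taken to be single-crossing.*

*Proof.* Apply Theorem 4.1 with rank bound $|\psi|+1$ or $d+1$, respectively, and use Proposition 3.1. In the first case, $N$ is polynomial in $|\psi|$. ∎

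The proof of Theorem 4.1 encodes a whole truth assignment in one real number $\theta$. The voters form $m$ families, and the voters of family $l$ have slopes close to $\theta^l$. A linear dependence within a family forces one of its voters to have an almost linear utility function. That voter supplies an approximate solution of a linear program whose variables stand for moments of $\theta$. Linear dependences between families force these moments to obey a short recurrence. Finally, a solution that obeys a short recurrence yields a satisfying assignment. We present these steps in reverse order, starting with the two that involve no preferences.

Throughout the section, $\psi$ has variables $x_1,\dots,x_n$, and
$$m=2(d+1)^2+1,\qquad D=2m^2.$$
The word *polynomial*, used of a quantity, means polynomially bounded in $|\psi|$ and $d$. We write $X\lesssim Y$ if $|X|\le2^{\mathrm{poly}}Y$, where the polynomial does not depend on the error parameter $\delta$ below.

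### 4.1 From low rank to a recurrence

**Lemma 4.3.** *Let $0<\delta<1$, and let $\mathcal E\subseteq\mathbb R^m$ be a nonzero subspace of dimension at most $d+1$. There are an index $l\in[m]$ and a real polynomial $\chi(T)=\sum_{a\le D}\chi_aT^a$ with the following properties.*

1. *We have $\chi_a\lesssim1$ for all $a$, and $|\chi(\zeta)|\ge1/2$ for some complex $\zeta$ with $|\zeta|=1$.*
2. *Let $u_1,\dots,u_m:\{0,\dots,D\}\to[-2,2]$. Suppose the vectors $(u_i(a))_i$ for $a\le D$ and $(u_i(a+i))_i$ for $a\le D-m$ are all within distance $\delta$ of $\mathcal E$. Then $\sum_a\chi_au_l(a)\lesssim\delta$.*

*Proof.* Let the columns of $B$ be an orthonormal basis of $\mathcal E$. For $t\in(-\infty,0]^m$ put $W=\operatorname{diag}(e^{t_i/2})$. Choose $t$ to minimise
$$\log\det(\delta^2I+B^\top W^2B)-\frac1{2(d+1)}\sum_it_i.$$
The minimum exists because the first term is bounded below. Put
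$$\Pi=WB(\delta^2I+B^\top W^2B)^{-1}B^\top W.$$
Then $0\preceq\Pi\preceq I$ and $\operatorname{tr}\Pi\le d+1$.

The derivative of the first term with respect to $t_i$ is $\Pi_{ii}$. Hence $\Pi_{ii}\le\frac1{2(d+1)}$ for all $i$, with equality if $t_i<0$. So at most $2(d+1)^2$ indices have $t_i<0$, and we can choose $l$ with $W_{ll}=1$.

The singular values of $(I-\Pi)WB$ have the form $\sigma\delta^2/(\sigma^2+\delta^2)\le\delta/2$. Therefore
$$\|(I-\Pi)Wv\|\lesssim\delta\quad\text{for all $v\in[-2,2]^m$ within distance $\delta$ of $\mathcal E$.}\tag{1}$$

Define
$$\mathcal N(T)=T^mI-\Pi\,\operatorname{diag}(T^{m-i})\,\Pi\,\operatorname{diag}(T^i),\qquad\chi=\det\mathcal N.$$
The entries of $\mathcal N$ have degree at most $2m$. So $\deg\chi\le D$, the adjugate of $\mathcal N$ has degree at most $D-2m$, and all their coefficients are $\lesssim1$.

For $|\zeta|=1$ and $\Delta=\operatorname{diag}(\zeta^i)$, we have $|\chi(\zeta)|=|\det(I-\Pi\Delta^*\Pi\Delta)|$. The matrix $\Pi\cdot\Delta^*\Pi\Delta$ is a product of two positive semidefinite matrices, so its eigenvalues are nonnegative. Its trace, averaged over the unit circle, is $\sum_i\Pi_{ii}^2\le1/2$. At a point $\zeta$ where the trace is at most $1/2$, we get $|\chi(\zeta)|\ge1/2$.

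Now let $T$ act on sequences by $(Tu)(a)=u(a+1)$, and put $\tilde u(a)=W(u_i(a))_i$. By (1), applying $\Pi$ changes both $\tilde u$ and $\operatorname{diag}(T^i)\tilde u$ by $\lesssim\delta$, on the stated ranges of $a$. Hence $\|(\mathcal N(T)\tilde u)(a)\|\lesssim\delta$ for $a\le D-2m$. Applying the adjugate gives $\|(\chi(T)\tilde u)(0)\|\lesssim\delta$. The $l$-th coordinate of this vector is the required sum. ∎

### 4.2 A linear program

For a prefix $\pi\in\{0,1\}^i$, put $\theta_\pi=\sum_{j\le i}\pi_j2^{-j}$. Define the following functions of an assignment $x$, all with values in $(0,1)$:
$$\theta=\theta_{x_1\dots x_n}+2^{-n-1},\qquad\rho_i=2^i(\theta-\theta_{x_1\dots x_i})\quad(0\le i\le n).$$

Let $Q$ range over the first $50n^2D^4+1$ odd primes. The *residue* of $\pi\in\{0,1\}^i$ is $2^i\theta_\pi\bmod Q$. The *event* $e_{Q,i,s}$ is the indicator that $x_1\dots x_i$ has residue $s$.

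A *test* is a formal product $e\mu\theta^a\rho_i^b$. Here $e=e_{Q,i,s}$ is an event, $\mu$ is a literal or the constant 1, and $a+b\le D$. There are polynomially many tests, and each takes values in $[0,1]$.

The linear program has an unknown $z(g)$ for each test $g$. Its constraints are as follows, where $e=e_{Q,i,s}$ and $\rho=\rho_i$.

- **(L1)** $0\le z(e\mu\theta^a\rho^b)\le z(e\mu)\le z(e)$, and $z(ex_j\theta^a\rho^b)+z(e\bar x_j\theta^a\rho^b)=z(e\theta^a\rho^b)$.
- **(L2)** $z(e\theta^{a+1}\rho^b)=\sum_{j\le i}2^{-j}z(ex_j\theta^a\rho^b)+2^{-i}z(e\theta^a\rho^{b+1})$ for $a+b<D$.
- **(L3)** $\sum_sz(e_{Q,i,s})=1$, and $z(e_{Q,0,s})=0$ for $s\ne0$.
- **(L4)** For $i\ge1$ and $\beta\in\{0,1\}$, let $e_\beta=e_{Q,i-1,s_\beta}$, where $2s_\beta+\beta\equiv s\pmod Q$. Then $z(e\mu)\le z(e_\beta\mu)+z(e_{1-\beta})$ and $z(e[x_i=\beta])\le z(e_\beta)$.
- **(L5)** $z(e\mu_1)+z(e\mu_2)+z(e\mu_3)\ge z(e)$ for each clause $\mu_1\vee\mu_2\vee\mu_3$.

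If $x^*$ satisfies $\psi$, then $z(g)=g(x^*)$ is a solution. The program may also be feasible when $\psi$ is unsatisfiable. The next lemma says that its solutions then cannot be arranged in low rank.

**Lemma 4.4.** *There is $\delta=2^{-\mathrm{poly}}$ with the following property. Let $z_1,\dots,z_m$ each satisfy (L1)–(L5) up to additive error $\delta$. Let $\mathcal E\subseteq\mathbb R^m$ be a nonzero subspace of dimension at most $d+1$. Suppose that, for every event $e$, the vectors*
$$(z_l(e\theta^a))_l\quad(a\le D)\qquad\text{and}\qquad(z_l(e\theta^{a+l}))_l\quad(a\le D-m)$$
*are within distance $\delta$ of $\mathcal E$. Then $\psi$ is satisfiable.*

*Proof.* For small $\delta$, all values $z_l(g)$ lie in $[-2,2]$ by (L1) and (L3). Lemma 4.3 gives a solution $z=z_l$ and a polynomial $\chi$ such that
$$\sum_a\chi_az(e\theta^a)\lesssim\delta\qquad\text{for every event }e.\tag{2}$$

For $i\ge1$, let $C_i$ be the set of prefixes $\pi\in\{0,1\}^i$ for which $\theta_\pi$ is at distance less than $2D2^{-i}$ from a complex root of $\chi$. Let $C_0$ consist of the empty prefix. Then $|C_i|\le5D^2$.

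A nonzero integer of absolute value below $2^n$ has fewer than $n$ prime factors. So we can fix one of our primes $Q$ such that, for each $i<n$, the prefixes in $C_i\times\{0,1\}$ have distinct residues.

*Claim.* Let $i\ge1$, $e=e_{Q,i,s}$, $\pi\in\{0,1\}^i\setminus C_i$ and $\epsilon\ge\delta$. If $z(e[x_j\ne\pi_j])\le\epsilon$ for all $j\le i$, then $z(e)\lesssim\epsilon$.

By (L1), $z(ex_j\theta^a\rho^b)$ differs from $\pi_jz(e\theta^a\rho^b)$ by $O(\epsilon)$. So (L2) allows us to substitute $\theta_\pi+2^{-i}\rho$ for $\theta$, one factor at a time, with total error $\lesssim\epsilon$. Then (2) becomes
$$\sum_b\frac{\chi^{(b)}(\theta_\pi)}{b!}\,2^{-ib}\,z(e\rho^b)\lesssim\epsilon.\tag{3}$$
All roots of $\chi$ are at distance at least $2D2^{-i}$ from $\theta_\pi$. Factorising $\chi$ therefore gives
$$\sum_{b\ge1}\frac{|\chi^{(b)}(\theta_\pi)|}{b!}2^{-ib}\le\Big(\big(1+\tfrac1{2D}\big)^D-1\Big)|\chi(\theta_\pi)|\le\tfrac23|\chi(\theta_\pi)|.$$
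By (L1), $z(e\rho^b)$ lies between $0$ and $z(e)$, up to $O(\delta)$. Thus (3) gives $z(e)\chi(\theta_\pi)\lesssim\epsilon$.

It remains to bound $\chi(\theta_\pi)$ from below. Every root $r$ satisfies $|\theta_\pi-r|\ge2^{-n}$ and $|\zeta-r|\le|\theta_\pi-r|+2$. Hence $|\chi(\theta_\pi)|\ge(2^{-n}/3)^D|\chi(\zeta)|\ge\frac12(2^{-n}/3)^D$. This proves the claim.

Put $\epsilon_i=\Gamma^i\delta$, for a sufficiently large $\Gamma=2^{\mathrm{poly}}$ independent of $\delta$. Call $e=e_{Q,i,s}$ *null* if $z(e)\le\epsilon_i$. Call it *pinned to $\pi$* if $\pi\in C_i$ has residue $s$ and $z(e[x_j\ne\pi_j])\le\epsilon_i$ for all $j\le i$. We show by induction on $i$ that every event with modulus $Q$ is null or pinned. For $i=0$ this follows from (L3).

For $i\ge1$, consider the events $e_0,e_1$ of (L4). If both are null, then so is $e$. They cannot both be pinned, because two distinct members of $C_{i-1}\times\{0,1\}$ would then have residue $s$. So suppose that $e_\beta$ is pinned to $\pi'$ and $e_{1-\beta}$ is null. For $\pi=\pi'\beta$, (L4) gives
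$$z(e[x_j\ne\pi_j])\le2\epsilon_{i-1}+\delta\qquad(j\le i).$$
If $\pi\in C_i$, then $e$ is pinned. Otherwise $e$ is null, by the claim.

Choose $\delta$ so that $\epsilon_n<1/(10Q)$ for all our primes. By (L3), some $e=e_{Q,n,s}$ has $z(e)\ge1/(2Q)$. This event is pinned to an assignment $\pi$. If $\pi$ falsified a clause, (L5) would give $z(e)\le4\epsilon_n$, a contradiction. ∎

### 4.3 Additive systems

Fix $\delta$ as in Lemma 4.4. For each $l\in[m]$, we rewrite the program as a system $\mathcal A_l$ of *additions* $X+Y=Z$ on positive variables. We allow $X=Y$.

Introduce a unit variable $\iota$ and a variable $X_g$ for each test $g$. For each test $g=e\theta^a$ with $a\le D-m$, introduce also $Y_g$. Write each constraint as $\sum_gc_gz(g)+c_0\ge0$, splitting equations into two inequalities, and give it a slack variable $W$. Impose the linear equations
$$W=\sum_gc_g(X_g-\iota)+(c_0+\delta/2)\iota,\qquad Y_g=X_{g\theta^l}.$$

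In each equation, clear denominators, move terms so that all coefficients are nonnegative, and add $\iota$ to both sides. Compute the two sides by repeated doubling and addition, using new variables. If the results are $Z_1$ and $Z_2$, add $Z_1+\iota=Z$ and $Z_2+\iota=Z$ with a new variable $Z$. The resulting systems $\mathcal A_l$ have polynomial size, and we use the same variable names in all of them.

Call a solution *admissible* if $\iota=1$ and all values lie in $(0,\Lambda_0]$. For suitable $\Lambda_0=2^{\mathrm{poly}}$ and $\delta_1=2^{-\mathrm{poly}}\le\delta/(2m)$, the construction has two properties.

- **(A1)** If $x^*$ satisfies $\psi$, then $\mathcal A_l$ has an admissible solution with $X_g=1+g(x^*)$ and $Y_g=1+\theta(x^*)^lg(x^*)$.
- **(A2)** Let $b$ assign nonnegative values to the variables, with $b(\iota)=1$, and satisfy each addition up to error $\delta_1$. Then $z(g)=b(X_g)-1$ satisfies (L1)–(L5) up to error $\delta$, and $|b(Y_g)-b(X_{g\theta^l})|\le\delta/(2m)$.

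Using linear programming, we compute an admissible *reference solution* of each $\mathcal A_l$.

If some $\mathcal A_l$ has none, then $\psi$ is unsatisfiable, and we output the $d+2$ cyclic shifts of an order on $d+2$ alternatives. This profile has no utility matrix of rank at most $d$. Indeed, in the matrix of utility differences between cyclically consecutive alternatives, each row sums to zero and has one negative entry, and these entries lie in distinct columns. Deleting one row and the column of its negative entry leaves a strictly diagonally dominant matrix of order $d+1$.

### 4.4 The gadget

From an admissible solution of $\mathcal A_l$ we build a finite family $\mathcal G_l$ of points in the plane. Points are labelled by the data used to construct them, so different labels may have equal coordinates. The construction depends on polynomial parameters $I$ and $S$, which we fix in Section 4.6. For $j\in\{0,\dots,d\}$, the *$j$-level* of a point $(x,y)$ is $x+jy$.

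**Scales.** Put $L=6d^2$. Let $K$ be the larger of $dL$ and the number of variables of $\mathcal A_l$. Define
$$\Omega=\{2^iu/q:\ i,u\in\mathbb Z,\ |u|\le K,\ q\in[d]\}.$$
Assign to each addition its own prime $\varpi>K$, of polynomial size, and put $M=3Kd^2\varpi_{\max}$.

Let $s,s'\in\Omega$, and let each of $a,a'$ be 1 or one of these primes. Unless $s=s'=0$ or $(s,a)=(s',a')$, we have
$$|sa-s'a'|\ge(|s|+|s'|)/M.\tag{4}$$
This is clear if $s$ or $s'$ is zero. Otherwise write $s=2^iu/q$ and $s'=2^{i'}u'/q'$, where we may assume $i\le i'$. The difference is nonzero by unique factorisation, and it is a multiple of $2^i/(qq')$. So its absolute value is at least $|s|/(Kd^2)$. Now use $|s'|\le|sa-s'a'|+|s|a$.

Choose powers of two, each of size $2^{\mathrm{poly}}$ and independent of $I$ and $S$, with
$$\Lambda_1>(M+1)\Lambda_0,\qquad\Lambda_2>5dKM\Lambda_1,\qquad\Lambda>4ML\varpi_{\max}\Lambda_2.$$
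Put $\Lambda_3=2^I\Lambda$ and $\lambda_0=(d+1)\Lambda_3$. Let $R$ be the least power of two above $(2d^2+1)\lambda_0$.

**Homes and triangles.** Number the variables $0,1,\dots$, giving $\iota$ the number 0. Let $h_X$ be $\Lambda_1$ times the number of $X$. The *home* of $X$ is the pair of reals $h_X,\ h_X+X$.

The *triangle* of an addition $X+Y=Z$ with prime $\varpi$ is the triple $t_0,\ t_0+X,\ t_0+Z$, where $t_0=\varpi\Lambda_2$. Its three *sides* have lengths $X$, $Y$ and $Z$, and belong to these variables.

**Lines.** A *line* is specified by a base $p$, a step $w$ and a height $J$. Put
$$\Sigma_J=\{2^iu/q:\ 0\le i\le J,\ q\in[d],\ u\in\mathbb Z,\ |u/q|\le L\}\subseteq\Omega.$$
The line contributes the points $(p+rw,\ r'w)$, for all $r,r'\in\Sigma_J$ such that $r+jr'\in\Sigma_J$ for $j=0,\dots,d$. Those with $r'=0$ are *axis points*, and their first coordinates are *axis levels*. Every $j$-level of a line point is an axis level.

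The *link* from $p$ to $t$ is the line with base $p$, step $(t-p)/2$ and height $I$. For each side $(t,t+X)$ belonging to a variable $X$, take the link from $h_X$ to $t+X$ and the link from $h_X+X$ to $t$. These two links have the same midpoint. Take also the *main line*, with base 0, step 1 and height $\log_2R$.

Include $d+1$ *copies* of all these lines. In copy $o\in\{0,\dots,d\}$, add $o\Lambda_3$ to every base.

**Growth points.** Include the points $\pm P_k(\lambda)$ for $k=0,\dots,d$, where
$$P_k(\lambda)=\lambda\,(d^2+1-k^2,\ 2k).$$
Here $\lambda$ runs through the values $\lambda_0(1+\frac1{4d^2})^i$ for $i=0,1,\dots$, up to the first one that exceeds $(L+2)R$. There are $O(d^2\log d)$ such values. The $j$-level of $P_k(\lambda)$ is
$$\lambda\,\big(d^2+1+j^2-(j-k)^2\big)\ \ge\ \lambda.\tag{5}$$

**Windows.** Let $\omega$ be a positive infinitesimal, and put $\omega_i=\omega(4d+4)^{-i}$. For each axis point $(v,0)$, include the pairs of points
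$$\big(v+\omega_i(-k\pm\tfrac14),\ \omega_i\big),\qquad0\le i\le S,\quad0\le k\le d.$$

This completes $\mathcal G_l$. The reduction does not know a satisfying assignment, so we need the gadget to look the same for all solutions.

**Lemma 4.5.** *The weak order of $\mathcal G_l$ by $j$-level, its weak order by $y$-coordinate, and the signs of the $y$-coordinates do not depend on the admissible solution.*

*Proof.* Windows only add fixed multiples of $\omega$ to the coordinates of axis points, so we can ignore them. Put $\kappa=1$ when comparing levels and $\kappa=0$ when comparing $y$-coordinates. The value 0 occurs as a $y$-coordinate, so the claim about signs is included.

A value arising from a link has the form
$$\kappa(o\Lambda_3+p)+s(t-p),$$
where $p$ lies in a home, $t$ lies in a triangle, $s\in\Omega$, and $s=0$ or $|s|\ge1/(2d)$. It is within $\Lambda_3/(2M)$ of $\kappa o\Lambda_3$. A value arising from a main line is a constant $\kappa o\Lambda_3+r$ with $r\in\Omega$. A value arising from a growth point is a constant, which is either 0 or larger in absolute value than all link values. It therefore suffices to compare a link value with a link value or a main value.

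Suppose $\kappa=1$ and the values come from different copies, with the link value in copy $o$. Link values from different copies are far apart. By (4), a main value from another copy either equals $o\Lambda_3$ or is at distance at least $\Lambda_3/M$ from it. Since $o\Lambda_3$ is also a main value of copy $o$, we may assume that both values come from copy 0.

Write a link value as $s\varpi\Lambda_2+E$, where $|E|\le(1+|s|)K\Lambda_1$. A main value has the same form, with $\varpi=1$, $s\in\Omega$ and $E=0$. There are three cases.

*Case 1: the link value has $s\ne0$, and the other value has $(s',\varpi')\ne(s,\varpi)$.* By (4), the leading terms differ by at least $\Lambda_2(|s|+|s'|)/M$. The two error terms total at most $5d(|s|+|s'|)K\Lambda_1$, which is smaller.

*Case 2: both are link values with $s=s'$, and either $s=0$ or they share a triangle.* Their difference is
$$(\kappa-s)(p-p')+s(t-t').$$
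If $s=\kappa$, its sign is fixed, because the order within a triangle is fixed. If $s\ne\kappa$ and the homes differ, the first term dominates. Indeed, $|\kappa-s|\ge|s|/M$ by (4), while $|p-p'|>M\Lambda_0$ and $|t-t'|\le\Lambda_0$. If both homes belong to the same variable $X$, then both terms are fixed multiples of $X$. Here we use that two sides of a triangle belong to $X$ only if the addition is $X+X=Z$.

*Case 3: a link value with $s=0$ is compared with a main value $r$.* The link value is a constant, or it is $h_X+X$ with $h_X\in\Omega$ and $h_X\ge\Lambda_1$. By (4), either $r=h_X$ or $|r-h_X|\ge\Lambda_1/M>\Lambda_0$. The sign is fixed in both cases. ∎

### 4.5 The profile

The voters are the pairs $(l,j)$ with $l\in[m]$ and $j\in\{0,\dots,d\}$. The alternatives are the points of $\mathcal G_1,\dots,\mathcal G_m$, built from the reference solutions, together with the following *shared* alternatives.

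Call $X$ a *shared variable* if it is $X_g$ or $Y_g$ for a test $g=e\theta^a$. For each shared $X$ and each copy $o$, add two alternatives $a^0_{o,X}$ and $a^1_{o,X}$. For the voters $(l,j)$, their levels are $o\Lambda_3+h_X$ and $o\Lambda_3+h_X+X$, with $X$ evaluated in the solution of $\mathcal A_l$. These are axis levels of $\mathcal G_l$.

Number all alternatives. The ranking of voter $(l,j)$ consists of blocks.

- The *middle block* contains $\mathcal G_l$ and the shared alternatives. They are ranked by $j$-level, with higher levels preferred.
- For $l'\ne l$, the points of $\mathcal G_{l'}$ with $y\ge0$ form one block, and those with $y<0$ form another. If $l'>l$, the first goes above the middle block and the second below it. If $l'<l$, it is the other way round. Blocks with larger $l'$ lie further from the middle. Within such a block, the voter prefers a larger value of $\operatorname{sign}(l'-l)\,y$, and then a larger value of $x$.

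Remaining ties go to the alternative with the larger number. The profile has $m(d+1)=O(d^3)$ voters and can be computed in polynomial time.

*Proof of Theorem 4.1(1).* Let $x^*$ satisfy $\psi$, and write $\theta=\theta(x^*)$. By Lemma 4.5, we may replace the reference solutions by the solutions in (A1) without changing the profile. Choose positive reals
$$1\gg\omega\gg\tau\gg\eta\gg\sigma_1\gg\dots\gg\sigma_m,$$
each sufficiently small in terms of the preceding ones.

Give voter $(l,j)$ the slope $\theta^l+j\sigma_l$. Give a point $(x,y)$ of $\mathcal G_{l'}$ the coordinates
$$\beta=(y+\eta)/\sigma_{l'},\qquad\alpha=x-\theta^{l'}\beta.$$
Give the shared alternatives the following coordinates $(\alpha,\beta)$:
$$a^0_{o,X}:(o\Lambda_3+h_X,\ 0),\qquad a^1_{o,X_g}:(o\Lambda_3+h_{X_g}+1+g(x^*),\ 0),\qquad a^1_{o,Y_g}:(o\Lambda_3+h_{Y_g}+1,\ g(x^*)).$$
Finally, add $\tau$ times the number of each alternative to its coordinate $\alpha$.

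Apart from this last term, voter $(l,j)$ assigns to a point of $\mathcal G_{l'}$ the utility
$$x+(\theta^l-\theta^{l'}+j\sigma_l)\,(y+\eta)/\sigma_{l'}.$$
For $l'=l$, this is the $j$-level plus $j\eta$. The utility of a shared alternative is its level plus $O(\sigma_l)$. So the middle block is ranked correctly, with ties broken by the $\tau$-term.

For $l'\ne l$, the factor $\theta^l-\theta^{l'}+j\sigma_l$ has the sign of $l'-l$, because $0<\theta<1$. Also $y+\eta$ is positive if $y\ge0$ and negative otherwise. The large factors $1/\sigma_{l'}$ now produce exactly the outer blocks. ∎

### 4.6 Low rank forces linearity

We first solve an exact functional equation.

**Lemma 4.6.** *Let $\varphi_0,\dots,\varphi_d$ be real functions on $\Sigma_0$. Suppose that $\sum_j\varphi_j(r+jr')=0$ whenever, for some $q\in[d]$, the numbers $r,r'$ lie in $\frac1q\mathbb Z$, and $r'$ and all $r+jr'$ lie in $[-L,L]$. Then each $\varphi_k$ agrees with a polynomial of degree less than $d$ on the integers in $[-2d,2d]$.*

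*Proof.* Fix $k$ and $q$, and let $T^c$ denote the shift by $c$. For each $j\ne k$, apply to the equation the difference operator in the direction $(-j,1)/q$ of the $(r,r')$-plane. This removes the term $\varphi_j$. With $a_j=|k-j|$, we obtain
$$\prod_{j\ne k}(T^{a_j/q}-1)\,\varphi_k(r)=0\qquad\text{for }r\in\tfrac1q\mathbb Z,\ |r|\le L-2d^2.$$
As a polynomial in $T^{1/q}$, this operator divides
$$F_q(T)=\prod_{j\ne k}\big(T^{a_j/\gcd(a_j,q)}-1\big),$$
which has degree at most $d^2$ in $T$. So $F_q(T)\varphi_k$ vanishes on the integers $r$ with $|r|\le L-3d^2$.

The greatest common divisor of $F_1,\dots,F_d$ is $(T-1)^d$. Indeed, 1 is a root of multiplicity $d$ of each of them. Any other root of $F_1$ is a root of unity whose order is divisible by a prime at most $d$. If $q$ is the largest power of this prime that is at most $d$, then no exponent in $F_q$ is divisible by the prime. So the root is not a root of $F_q$.

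Write $(T-1)^d$ as a combination of the $F_q$, with polynomial coefficients of degree at most $d^2$. It follows that $(T-1)^d\varphi_k$ vanishes on the integers $r$ with $|r|\le L-4d^2=2d^2$. ∎

**Lemma 4.7.** *There are polynomial $I$ and $S$ with the following property. Let $U$ be a utility matrix of rank at most $d$ for the profile, and let $l\in[m]$. Then there are a voter $(l,k)$, a real $\gamma$, and an assignment $b$ satisfying the hypothesis of (A2) for $\mathcal A_l$, such that for all shared variables $X$,*
$$\Big|\,b(X)-\gamma\sum_{o=0}^d\big(U_{(l,k)}(a^1_{o,X})-U_{(l,k)}(a^0_{o,X})\big)\Big|\le\delta_1.\tag{6}$$

*Proof.* In this proof, $C$ denotes positive quantities bounded by $2^{\mathrm{poly}(d)}$, independent of $I$ and $S$.

The $d+1$ rows $U_{(l,j)}$ are linearly dependent. So there are multiples $f_j=c_jU_{(l,j)}$, not all zero, with
$$\sum_{j=0}^df_j=0.\tag{7}$$
Each $f_j$ is increasing, decreasing or zero along the ranking of $(l,j)$. For each axis level $v$, fix an axis point $(v,0)$ and let $\varphi_j(v)$ be the value of $f_j$ there. Rescale (7) so that $|\varphi_j(R)-\varphi_j(-R)|\le1$ for all $j$, and $\varphi_k(R)-\varphi_k(-R)=1$ for some $k$. Then $f_k$ is increasing.

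*Step 1: the functions $f_j$ have bounded variation.* Put
$$H(\lambda)=\sum_j|f_j(P_j(\lambda))-\varphi_j(0)|,\qquad\lambda'=\lambda\big(1+\tfrac1{4d^2}\big).$$
By (5), for $j\ne j'$ the $j$-level of $P_{j'}(\lambda')$ lies strictly between 0 and the $j$-level of $P_j(\lambda)$. So (7) gives
$$|f_{j'}(P_{j'}(\lambda'))-\varphi_{j'}(0)|\le\sum_{j\ne j'}|f_j(P_j(\lambda))-\varphi_j(0)|.$$
Hence $H(\lambda')\le dH(\lambda)$. Also $H(\lambda_0)\le d+1$, by the choice of $R$. The same bounds hold for the points $-P_j(\lambda)$.

After $O(d^2\log d)$ steps, $\lambda$ exceeds the absolute values of the levels of all line points and window points. So each $f_j$ varies by at most $C$ on these points.

*Step 2: equal levels have almost equal values.* Fix an axis point $(v,0)$. Let $\Delta_i(j,j')$ be the absolute difference of the values of $f_j$ on its window pair with indices $(i,j')$. By (7),
$$\Delta_i(j',j')\le\sum_{j\ne j'}\Delta_i(j,j').$$
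The $j$-levels of this pair are $v+\omega_i(j-j'\pm\frac14)$. For fixed $j$ and $i\ge1$, these $d+1$ intervals are disjoint and lie strictly between $v-\omega_{i-1}/4$ and $v+\omega_{i-1}/4$. By monotonicity,
$$\sum_{j'}\Delta_i(j,j')\le\Delta_{i-1}(j,j).$$
Summing both inequalities gives $\sum_j\Delta_i(j,j)\le\frac12\sum_j\Delta_{i-1}(j,j)$. With Step 1, we conclude that
$$|f_j(a)-\varphi_j(v)|\le C2^{-S}\quad\text{for each $a$ in the middle block with $j$-level $v$.}\tag{8}$$

*Step 3: the functions are almost polynomial along lines.* By (7) and (8), the numbers $\varphi_j(v)$ satisfy the equations
$$\sum_j\varphi_j(x+jy)=0\qquad\text{for all line points }(x,y),$$
each up to error $C2^{-S}$. This system has coefficients in $\{0,1\}$, and its size does not depend on $S$. So it has an exact solution $\varphi^*$ with $|\varphi_j^*(v)-\varphi_j(v)|\le\eta$ throughout. Here $\eta=2^{\mathrm{poly}-S}$, and the polynomial depends on $I$ but not on $S$. We will choose $S$ so that $\eta\le4^{-I}$ and $\eta\le1/4$.

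Consider a line $(p,w,J)$. For each $i\le J$, apply Lemma 4.6 to the functions $r\mapsto\varphi_j^*(p+2^irw)$. The polynomials obtained for consecutive $i$ agree at $2d+1$ points. Thus $r\mapsto\varphi_k^*(p+rw)$ agrees with a single polynomial of degree less than $d$ on the set
$$\{2^iu:\ 0\le i\le J,\ u\in\mathbb Z,\ |u|\le2d\}.$$

For a link, this polynomial varies by at most $C$ on the points $2^Iu$. By interpolation, its coefficient of $r^a$ is at most $C2^{-aI}$ in absolute value, for each $a\ge1$. Hence
$$|\varphi_k(p)-2\varphi_k(p+w)+\varphi_k(p+2w)|\le C4^{-I}.\tag{9}$$

*Step 4: additions are respected.* Define
$$\tilde b(X)=\sum_{o=0}^d\big(\varphi_k(o\Lambda_3+h_X+X)-\varphi_k(o\Lambda_3+h_X)\big)\ \ge\ 0.$$
The two links of a side have the same midpoint. So by (9), in each copy, the increment of $\varphi_k$ over a side equals its increment over the corresponding home, up to $C4^{-I}$. The increments over the first two sides of a triangle add up to the increment over the third. Therefore
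$$|\tilde b(X)+\tilde b(Y)-\tilde b(Z)|\le C4^{-I}\qquad\text{for every addition }X+Y=Z.\tag{10}$$

*Step 5: the unit is not too small.* View the polynomials of the $d+1$ main lines as functions of the level. They agree at $0,\Lambda_3,\dots,d\Lambda_3$, so they are all the same polynomial $\Phi$. We have $\Phi(R)-\Phi(-R)\ge1/2$. Hence $\Phi(v+1)-\Phi(v)\ge1/(4R)$ for some integer $v$ with $|v|\le R$.

The ratio $R/\Lambda_3$ is polynomial in $d$. Interpolating $\Phi(v+1)-\Phi(v)$ at the nodes $o\Lambda_3$ therefore gives a copy $o$ with
$$|\Phi(o\Lambda_3+1)-\Phi(o\Lambda_3)|\ge\frac1{C\Lambda_3}.$$
All terms of $\tilde b(\iota)$ are nonnegative, so
$$\tilde b(\iota)\ge\frac{2^{-I}}{C\Lambda}-2\eta.\tag{11}$$

The error in (10) decays like $4^{-I}$, while the bound in (11) decays only like $2^{-I}$. Choose a polynomial $I$ so that the error in (10) is at most $\delta_1\tilde b(\iota)$ whenever $\eta\le4^{-I}$. Then choose a polynomial $S$ so that $\eta\le4^{-I}$, and so that $2(d+1)$ times the error in (8) is at most $\delta_1\tilde b(\iota)$.

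Now $b=\tilde b/\tilde b(\iota)$ satisfies the hypothesis of (A2). By (8), it satisfies (6) with $\gamma=c_k/\tilde b(\iota)$. ∎

*Proof of Theorem 4.1(2).* Suppose $U$ is a utility matrix of rank at most $d$. For each $l$, take $k_l$, $\gamma_l$ and $b_l$ from Lemma 4.7, and put $z_l(g)=b_l(X_g)-1$. By (A2), each $z_l$ satisfies (L1)–(L5) up to error $\delta$.

Let $\mathcal E\subseteq\mathbb R^m$ be spanned by the all-ones vector and the columns of the matrix whose $l$-th row is $\gamma_lU_{(l,k_l)}$. Then $\dim\mathcal E\le d+1$.

Let $g=e\theta^a$. By (6) for $X_g$, the vector $(z_l(g))_l$ is within $\delta$ of $\mathcal E$. For $a\le D-m$, (6) for $Y_g$ and (A2) show the same for $(z_l(g\theta^l))_l$. By Lemma 4.4, $\psi$ is satisfiable. ∎

## 5. Precision

We now show that extra dimensions cannot remove the need for large coordinates. The *size* of a rational embedding is the total number of bits in the numerators and denominators of its coordinates. This section is independent of Section 4, and its notation is local.

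**Theorem 5.1.** *Let $d\ge2$ and $n\ge4d$. There is a planar linear profile with $n^{O(d)}$ voters and alternatives such that every integer utility matrix of rank at most $d$ has an entry of absolute value at least $2^{2^{n/(2d)}}$.*

The proof considers $n^2$ nested scales. At each scale, low rank forces most of the voters associated with that scale to increase a certain logarithmic utility ratio by a constant factor. A counting argument then shows that these increases must accumulate for some voter.

*Proof.* Put
$$k=4d,\quad c=\tfrac1{2d},\quad G_0=2(d+1)^2,\quad m=d(G_0+kn)+1,\quad s_1=G_0(m+1),\quad s_{i+1}=2ms_i.$$

**Voters.** For each $k$-element set $T\subseteq[n^2]$, take a grid of voters indexed by $u\in[m]^{T\cup\{0\}}$. The voter with index $u$ has slope $4^\kappa$, where
$$\kappa=u_0+\sum_{i\in T}2s_iu_i.$$
An *$i$-line* is a set of $m$ voters of one grid that differ only in $u_i$.

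**Alternatives.** Let $\mathcal X=\{0,m+1,\dots,(G_0-1)(m+1)\}$. Take the following points $(\alpha,\beta)$:

- the points $\pm(4^x,0)$, for $x\in\mathcal X\cup\{s_1,\dots,s_{n^2+1}\}$;
- for each voter and each $x\in\mathcal X$, the pair $4^x(-4^{u_0}\pm2,\ 4^{u_0-\kappa})$;
- for each voter and each $i\in T$, the pair $\pm(0,\ 4^{s_i+1-\kappa})$.

Voters rank by $\alpha+4^\kappa\beta$. We break ties by slightly perturbing the coordinates $\alpha$. The resulting profile is planar linear and has size $n^{O(d)}$.

Let $U$ be an integer utility matrix of rank at most $d$. Put
$$Z_v(x)=U_v(4^x,0)-U_v(-4^x,0)\ge1,\qquad G_i(v)=\log_2\frac{Z_v(s_i)}{Z_v(0)}\quad(i\ge1).$$
Both are increasing, in $x$ and in $i$ respectively. Let $\tau_h=G_0(1+c)^h$. We show that $G_i(v)\ge\tau_n$ for some $i$ and $v$. This proves the theorem, since $U$ then has an entry of absolute value at least $2^{\tau_n-1}$, and $\tau_n-1\ge2^{cn}$. Suppose instead that $G_i(v)<\tau_n$ always.

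*Claim 1. On each 0-line, all but at most $dG_0$ voters have $G_1(v)\ge G_0$.*

Fix $x\in\mathcal X$. Suppose $d+1$ voters on the line have $Z_v(x+m+1)<2Z_v(x)$. Form the matrix whose $(v,v')$ entry is the positive difference of $U_v$ on the pair that belongs to $v'$ and $x$.

In the planar model, $v$ evaluates this pair as $4^x(4^{u_0}-4^{u_0'}\pm2)$. For fixed $v$, these intervals are disjoint and lie inside $(-4^{x+m+1},4^{x+m+1})$. The interval for $v'=v$ contains $[-4^x,4^x]$ in its interior. So the diagonal entry exceeds $Z_v(x)$, and the row sum is less than $2Z_v(x)$. The matrix is strictly diagonally dominant, contradicting the rank bound.

Thus each of the $G_0$ values of $x$ has at most $d$ exceptional voters. For every other voter, $Z_v$ doubles $G_0$ times between 0 and $s_1$. This proves Claim 1.

*Claim 2. For $i\ge1$ and $h\ge0$, each $i$-line has at most $d$ voters with $\tau_h\le G_i(v)\le G_{i+1}(v)<\tau_{h+1}$.*

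Suppose there are $d+1$ such voters. Form the matrix whose $(v,v')$ entry is the positive difference of $U_v$ on the pair that belongs to $v'$ and $i$, divided by $Z_v(s_i)$.

In the planar model, $v$ evaluates this pair as $\pm4^x$, where $x=s_i+1+2s_i(u_i-u_i')$. We always have $x<s_{i+1}$, so all entries are less than $2^{c\tau_h}$. On the diagonal, $x>s_i$, so the entries exceed 1. If $u_i<u_i'$, then $x<0$, so the entry is less than $2^{-\tau_h}$.

In the determinant, the diagonal term exceeds 1. Every other term has absolute value less than $2^{-\tau_h+dc\tau_h}\le2^{-G_0/2}<1/(d+1)!$. So the matrix is nonsingular, a contradiction. This proves Claim 2.

Call $v$ *wide* if $G_1(v)\ge G_0$. A wide voter *advances at $i$* if $G_i(v)<\tau_h\le G_{i+1}(v)$ for some $h$. Each wide voter advances at fewer than $n$ indices.

Consider the grid of a set $T$. By the two claims, the fraction of its voters that are not wide, or that fail to advance at some $i\in T$, is at most $(dG_0+kdn)/m<1$. So for every $T$, some wide voter advances at all $i\in T$.

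The set of indices at which $v$ advances is determined by which of the numbers
$$Z_v(s_i)-2^{\tau_h}Z_v(0)\qquad(i\in[n^2+1],\ 0\le h<n)$$
are negative. These are $n^3+n$ linear forms on the row space of $U$, which has dimension at most $d$. By the Sauer–Shelah bound for halfspaces, at most $(n^3+n+1)^d$ different sets occur. Each of them contains at most $\binom nk$ sets $T$. Hence
$$n^{4d}\binom nk\le\binom{n^2}k\le(n^3+n+1)^d\binom nk,$$
which is false for $n\ge2$. ∎

**Corollary 5.2.** *There is a constant $c>0$ such that, for each fixed $d\ge2$, there are arbitrarily large 2-Euclidean profiles all of whose rational embeddings in $\mathbb R^d$ have size at least $2^{N^{c/d}}$. There is also a family of 2-Euclidean profiles with no polynomial-size rational embeddings in dimension at most $c\log N/\log\log N$.*

*Proof.* Take a rational embedding of size $B$ in $\mathbb R^d$, and multiply it by the product of its denominators. Proposition 3.1 then gives an integer utility matrix of rank at most $d+1$, with entries at most $3d\,2^{4B}$ in absolute value. Apply Theorem 5.1 with rank bound $d+1$. This gives $N\le n^{O(d)}$ and $4B+\log_2(3d)\ge2^{n/(2d+2)}$.

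For the first claim, let $n$ grow. For the second, let $d$ grow and take $n=(d+1)^3$. Then $\log N=O(d\log d)$ and $B\ge2^{\Omega(d^2)}$. ∎

## 6. Other Metrics and Models

Theorem 4.1 applies to every domain that lies between its two cases.

**Theorem 6.1.** *Let $\mathcal R$ be a set of profiles that contains all planar linear profiles. Suppose that, for some constant $r$, every member of $\mathcal R$ has a utility matrix of rank at most $r$. Then recognising $\mathcal R$ is NP-hard, even with $O(r^3)$ voters. Unless P = NP, the domain $\mathcal R$ has no characterisation by finitely many forbidden configurations.*

*Proof.* The first claim follows from Theorem 4.1 with $d=\max\{r,2\}$. A finite list of forbidden configurations can be checked in polynomial time. ∎

For each fixed $d\ge2$, the theorem covers the following models.

- **Valence.** Each alternative receives an additive bonus on top of its negative squared distance. The rank is at most $d+1$.
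- **Voter-specific metrics.** Each voter measures distance by their own positive definite quadratic form. The utilities are polynomials of degree two in the position of the alternative, so the rank is at most $\binom{d+2}2$.
- **The $\ell_p$-metric for fixed even $p$.** Expanding $-\|x(v)-x(a)\|_p^p$ gives rank at most $pd+1$. To embed a planar linear profile, choose $w_v$ so that the gradient of the norm at $w_v$ is a positive multiple of $(1,q_v)$. Then place $v$ at $Rw_v$ for large $R$.
- **Spherical and hyperbolic space.** The cosine, respectively the hyperbolic cosine, of the distance is a bilinear form in $d+1$ coordinates. A Euclidean embedding transfers to these spaces after it is shrunk sufficiently, because all its inequalities are strict.

## 7. Conclusions

The difficulty of multidimensional unfolding does not come from insisting on the exact dimension. Data that fit in the plane can be NP-hard to fit in polynomially many dimensions. In any fixed number of dimensions, they can require coordinates that are too long to write down.

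Several questions remain. Our exponent $\varepsilon$ is small, and we have not tried to optimise it. In terms of the number of voters, our gap has order $|V|^{1/3}$, whereas dimension $|V|$ always suffices. It is also open whether the precision bound extends to dimension $N^\varepsilon$.

Finally, we prove that the gap problem is NP-hard, and we do not know whether it is $\exists\mathbb R$-hard. There is a concrete obstacle. If $\alpha_a$, $\beta_a$ and $q_v$ are complex, the matrix $\operatorname{Re}(\alpha_a+q_v\beta_a)$ has rank at most three. A reduction with planar linear yes-instances would therefore have to exclude such complex configurations from its no-instances as well as real ones. Approximating the Euclidean dimension may thus be easier than computing it exactly, although both are NP-hard.
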